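# Simplicity of reduced amalgamated free product C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for the simplicity of a reduced free product of two C\*-algebras, amalgamated over an arbitrary subalgebra with respect to faithful conditional expectations. We assume an index inequality which, for groups, says that the amalgam is nondegenerate. Apart from the case of two inclusions of index two, it follows that an amalgamated free product of simple C\*-algebras is simple, and that over a simple subalgebra the index inequality is itself equivalent to simplicity.

## Introduction.

Let $D\subseteq A_1$ and $D\subseteq A_2$ be unital inclusions of C\*-algebras, with faithful conditional expectations $E_i:A_i\to D$. Voiculescu's reduced amalgamated free product [23],
$$(\mathfrak A,E)=(A_1,E_1)*_D(A_2,E_2),$$
is characterized by the following properties:

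1. $\mathfrak A$ is generated by copies of $A_1$ and $A_2$ that agree on $D$;
2. $E:\mathfrak A\to D$ is a conditional expectation extending $E_1$ and $E_2$;
3. $E$ vanishes on alternating products of elements of $\ker E_1$ and $\ker E_2$;
4. $\mathfrak A$ acts faithfully on the Hilbert $D$-module $L^2(\mathfrak A,E)$.

The model is $C^*_r(G_1*_HG_2)$, with $A_i=C^*_r(G_i)$ and $D=C^*_r(H)$. Reduced crossed products by free products of groups are further examples, and reduced HNN extensions are corners of such algebras.

The question of when $\mathfrak A$ is simple goes back to Powers' theorem on $C^*_r(F_2)$ [20]. For $D=\mathbf C$, Paschke and Salinas [18] and Avitzour [1] proved simplicity when the kernels of the states contain suitable unitaries. Dykema [7] found the exact condition for finite dimensional abelian $A_i$: the masses of an atom of $A_1$ and an atom of $A_2$ must always add up to less than $1$. He also conjectured the conditions for all abelian and for all finite dimensional algebras.

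For general $D$, McClanahan [16] and Ivanov [12] gave sufficient conditions of Avitzour's kind. More recently, selflessness, which implies simplicity, has been proved under further sufficient conditions in [9] and, with amalgamation, in [10]. The only exact criteria we know with infinite dimensional $D$ concern groups. For nondegenerate amalgams of groups they are due to Ivanov and Omland [13] and to Bryder, Ivanov and Omland [5], and they rest on the boundary theory of [15] and [4].

In this paper we find an exact criterion for arbitrary $D$, $A_1$ and $A_2$. No unitaries, traces, separability or approximation properties are assumed. To each $E_i$ we attach a lower index $\kappa_i\in[1,\infty]$. For groups it is $[G_i:H]$, and for a measure it is the reciprocal of the mass of the largest atom. Our hypothesis is
$$\frac1{\kappa_1}+\frac1{\kappa_2}<1. \tag{1}$$
For groups this is nondegeneracy, and for finite dimensional abelian algebras over $\mathbf C$ it is Dykema's condition. We show that under (1) every nonzero maximal ideal of $\mathfrak A$ meets $A_1$ or $A_2$. This gives a criterion for simplicity that mentions only the two inclusions.

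The proof takes place in the algebra generated by $\mathfrak A$ and the projections onto words with a prescribed type of first letter. Its relation to Bass–Serre trees and Cuntz–Pimsner algebras was worked out by Hasegawa [11]. Pushing a state out to the boundary is an idea from [15] and [4]. The alternative between gauge invariance and periodicity is that of Olesen and Pedersen [17] and Schweizer [21]. Here the inequality (1) takes the place of the group elements in the first of these arguments, and it excludes periodicity in the second.

The results are stated in §1, and §2 collects facts about indices and words. In §3 a maximal ideal is carried to the larger algebra, and in §4 the criterion is proved. The cases of simple $A_i$ and of simple $D$ are treated in §5. Two conjectures are made in §6.

## §1. Statement of the main results.

Ideals are closed and two-sided, and representations are unital. An element is *full* if it lies in no proper ideal. We write $A_i^\circ=\ker E_i$, and $i'$ denotes the element of $\{1,2\}$ other than $i$.

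Let $E:A\to D$ be a faithful conditional expectation. For a row $u=(u_1,\dots,u_n)$ of elements of $A$ we have $uu^*=\sum_ku_ku_k^*\in A$ and $E(u^*u)=[E(u_k^*u_l)]\in M_n(D)$. Call $u$ *$E$-contractive* if $E(u^*u)\le1$. Put
$$\begin{aligned}
\operatorname{Ind}(E)&=\sup\{\|uu^*\| : u\text{ is $E$-contractive}\},\\
\kappa(E)&=\sup\{c : uu^*\ge c1\text{ for some $E$-contractive }u\}.
\end{aligned}$$
Then $1\le\kappa(E)\le\operatorname{Ind}(E)\le\infty$. Normalizing a row $z$ by $(E(z^*z)+\epsilon)^{-1/2}$ shows that $\operatorname{Ind}(E)$ is the least $\lambda$ for which $\lambda E-\mathrm{id}$ is completely positive. It is thus the completely positive form of the Pimsner–Popa index [19]. We call $\kappa(E)$ the *lower index* and write $\kappa_i=\kappa(E_i)$. For $C^*_r(H)\subseteq C^*_r(G)$, rows of coset representatives show that both numbers equal $[G:H]$.

A pair $(I_1,I_2)$ of proper ideals of $D$ is *invariant* if
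$$E_i(a^*I_{i'}a)\subseteq I_i\qquad(a\in A_i^\circ,\ i=1,2).$$

**Theorem 1.** *Assume (1). Then every nonzero maximal ideal of $\mathfrak A$ contains a nonzero element of $A_1$ or of $A_2$. Moreover, the following are equivalent:*

*(a) $\mathfrak A$ is simple;*

*(b) every nonzero element of $A_1\cup A_2$ is full in $\mathfrak A$;*

*(c) whenever $(I_1,I_2)$ is an invariant pair, $i\in\{1,2\}$, and $K$ is an ideal of $A_i$ with $E_i(K)\subseteq I_i$, we have $K=0$.*

In the next two results, (1) is not assumed.

**Theorem 2.** *Let $A_1$ and $A_2$ be simple and different from $D$. Unless $\operatorname{Ind}(E_1)=\operatorname{Ind}(E_2)=2$, the algebra $\mathfrak A$ is simple.*

**Theorem 3.** *Let $D$ be simple and different from $A_1$ and $A_2$, and exclude the case $\operatorname{Ind}(E_1)=\operatorname{Ind}(E_2)=2$. Then $\mathfrak A$ is simple if and only if (1) holds.*

The excluded case is the analogue of the infinite dihedral group. It must be excluded from Theorem 2, because the free product of two copies of $M_2(\mathbf C)$ over the diagonal is $M_2(C(\mathbf T))$.

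**Corollary 4.** *Let $A$ be a simple unital C\*-algebra, $B\subseteq A$ a unital subalgebra and $\theta:B\to A$ a unital embedding. Let faithful conditional expectations onto $B$ and $\theta(B)$ be given. Unless $B=\theta(B)=A$, the reduced HNN extension is simple.*

## §2. Preliminaries.

A row $u$ in $A$ defines an adjointable operator $U:D^n\to L^2(A,E)$ with $U^*U=E(u^*u)$. So $u$ is $E$-contractive if and only if $UU^*\le1$.

**Lemma 2.1.** *Let $E:A\to D$ be a faithful conditional expectation and let $\kappa=\kappa(E)$.*

*(i) If $\kappa<\infty$, there is a nonzero representation $\pi$ of $A$ with $\|\pi(uu^*)\|\le\kappa$ for all $E$-contractive $u$. In particular, $\kappa=\operatorname{Ind}(E)$ if $A$ is simple.*

*(ii) If $A\ne D$ then $\operatorname{Ind}(E)\ge2$.*

*(iii) If $c<\kappa-1$, there is an $E$-contractive row $v$ with entries in $\ker E$ and $vv^*\ge c1$.*

*Proof.* (i) If $u$ and $v$ are $E$-contractive and $a^*a+b^*b\le1$, then the concatenated row $(a^*u,b^*v)$ is $E$-contractive. Taking $a$ and $b$ scalar shows that the elements $uu^*$ form a convex set. This set misses the open convex set of self-adjoint elements with spectrum in $(\kappa,\infty)$. By the Hahn–Banach theorem there is a state $\omega$ with $\omega(uu^*)\le\kappa$ for all $E$-contractive $u$.

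Now let $\|a\|\le1$, let $b=(1-a^*a)^{1/2}$, and let $vv^*\ge c1$. Then $\omega(a^*uu^*a)+c\,\omega(b^2)\le\kappa$. Letting $c$ increase to $\kappa$ gives $\omega(a^*uu^*a)\le\kappa\,\omega(a^*a)$. The GNS representation of $\omega$ is as required.

(ii) Take $a\in\ker E$ with $\|E(a^*a)\|=1$. The row $(1,a)$ is $E$-contractive and $\|1+aa^*\|\ge2$.

(iii) After a slight rescaling, we find a row $u$ with $\|E(u^*u)\|<1$ and $uu^*\ge(c+1)1$. Let $d=E(u)$ and $g=(1-d^*d)^{1/2}$. Then $g$ is invertible, and $v=(u-d)g^{-1}$ is $E$-contractive with entries in $\ker E$. We have $u=(1,v)\binom dg$, where $\binom dg$ is an isometry. Hence $uu^*\le1+vv^*$. ∎

We return to the free product. A *reduced word* is a nonempty alternating product of elements of $A_1^\circ$ and $A_2^\circ$, and a letter from $A_i^\circ$ has *type* $i$. Let $W_n^i$ be the linear span of the reduced words of length $n$ whose **last** letter has type $i$. Put
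$$W^i=\sum_{n\ge1}W^i_n,\qquad W^i_{>L}=\sum_{n>L}W^i_n,\qquad \mathfrak A_0=D+W^1+W^2 .$$
Then $\mathfrak A_0$ is a dense \*-subalgebra of $\mathfrak A$.

Let $F=L^2(\mathfrak A,E)$, with $\langle x,y\rangle=E(x^*y)$ and $\|x\|_2=\|\langle x,x\rangle\|^{1/2}$. The subspaces $D$ and $W^i_n$ are mutually orthogonal in $F$. Freeness gives
$$\langle\xi\eta,\xi\eta\rangle=\big\langle\eta,\langle\xi,\xi\rangle\eta\big\rangle \tag{2}$$
if $\xi\in D+W^i$ and $\eta$ is a sum of reduced words of one length that begin with type $i'$. The same formula holds if $\xi\in W^i$ and $\eta\in A_{i'}$. Applying (2) letter by letter, we get for every invariant pair that
$$E(w^*dw)\in I_i\quad\text{if $d\in I_j$ and the reduced word $w$ begins with type $j'$ and ends with type $i$.} \tag{3}$$

There are conditional expectations $\Phi_i:\mathfrak A\to A_i$ with $E=E_i\circ\Phi_i$ (see [3]). The next lemma is known [6], [12]; we include its short proof.

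**Lemma 2.2.** *$E$ is faithful.*

*Proof.* Let $x\ge0$ and $z\in\mathfrak A$. If $E(z^*xz)=0$ then $\Phi_i(z^*xz)=0$, and so $E((za)^*x(za))=0$ for all $a\in A_i$. Hence $E(x)=0$ implies that $x^{1/2}$ annihilates every word in $F$, and therefore $x=0$. ∎

We may thus regard $\mathfrak A$ as a subspace of $F$. We write $T[\xi]$ for the value of an operator $T$ at $\xi\in F$.

Let $P_i$ be the projection of $F$ onto the closed span of the reduced words whose **first** letter has type $i$, and let $P_i^\perp=1-P_i$. These projections commute with $D$, and
$$P_1P_2=0,\qquad P_i^\perp aP_i^\perp=E_i(a)P_i^\perp\quad(a\in A_i). \tag{4}$$
Let $\mathcal T_0$ be the \*-algebra generated by $A_1$, $A_2$, $P_1$ and $P_2$, and let $\mathcal T$ be its norm closure.

The grading of $F$ by length implements an action $\gamma$ of the circle on $\mathcal T$. Indeed, $D$ and the $P_i$ have degree $0$, and each $a\in A_i^\circ$ decomposes as
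$$a=aP_i^\perp+P_iaP_i+P_i^\perp a,$$
where the terms have degrees $1$, $0$ and $-1$. In particular, $\mathcal T_0$ is spanned by homogeneous elements. For $w\in W^i$, put $s(w)=wP_i^\perp$.

**Lemma 2.3.** *(i) If $a_1\cdots a_n$ is a reduced word beginning with type $j$, then $s(a_1\cdots a_n)=s(a_1)\cdots s(a_n)$. This operator has degree $n$, and its range lies under $P_j$.*

*(ii) If $v\in W_n^i$ and $w\in W_n^j$, then $s(v)^*s(w)=\delta_{ij}\langle v,w\rangle P_i^\perp$.*

*(iii) For each $T\in\mathcal T_0$ there is $L$ such that $T[w]\in W^i$ and $Ts(w)=s(T[w])$ for all $w\in W^i_{>L}$ and $i=1,2$.*

*Proof.* Parts (i) and (ii) follow from (4) by induction on $n$, because $P_{i}\le P_{i'}^\perp$. For (iii), it suffices to treat the generators, each of which lowers length by at most one. For $T=P_j$ use (i). For $T=a\in A_j$, note that $aw\in W^i$ when $w\in W^i_{>1}$. ∎

## §3. Carrying an ideal to the boundary.

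In this section and the next we assume (1), that is, $\kappa_i>1$ and $(\kappa_1-1)(\kappa_2-1)>1$. By Lemma 2.1(iii) we may fix numbers $c_i>0$ and $E_i$-contractive rows $u^{(i)}$ with entries in $A_i^\circ$ such that
$$u^{(i)}u^{(i)*}\ge c_i1,\qquad c_1c_2>1 .$$
Let $Z_n^i$ be the row of all products of $n$ letters taken alternately from these two rows, starting with $u^{(i)}$. It is $E$-contractive by freeness, the element $Z_n^iZ_n^{i*}$ is invertible, and
$$Z_{2m}^iZ_{2m}^{i*}\ge(c_1c_2)^m1. \tag{5}$$
Invertibility has two consequences.

**(A)** The adjoints of the entries of $Z_n^i$ lie in $W_n^i$. So in any representation of $\mathfrak A$, no nonzero vector is annihilated by all of $W_n^i$.

**(B)** If $d\in D$ is nonzero, then $dZ_n^i\ne0$. So, by Lemma 2.2, $D$ acts faithfully, hence isometrically, on the closed span in $F$ of the reduced words of length $n$ that begin with type $i$.

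**Lemma 3.1.** *Let $\pi$ be a representation of $\mathfrak A$, let $h$ be a nonzero vector, and let $K\subseteq\mathfrak A$ satisfy $\pi(K)\pi(W^i)h=0$.*

*(i) $K$ generates a proper ideal of $\mathfrak A$.*

*(ii) If $\pi$ extends to a representation of $\mathcal T$ with $\pi(P_i)h=0$, then $K$ generates a proper ideal of $\mathcal T$.*

*Proof.* Suppose the conclusion fails. Then there is an invertible element $y=\sum_kT_k'x_kT_k$ with $x_k\in K$, where $T_k\in\mathfrak A_0$ in case (i) and $T_k\in\mathcal T_0$ in case (ii). For $n$ large and $w\in W_n^i$ we have $\pi(T_k)\pi(w)h\in\pi(W^i)h$. In case (ii) this follows from $\pi(w)h=\pi(s(w))h$ and Lemma 2.3(iii). Hence $\pi(y)\pi(w)h=0$, so $\pi(W_n^i)h=0$. This contradicts (A). ∎

**Proposition 3.2.** *Every proper ideal $J$ of $\mathfrak A$ generates a proper ideal of $\mathcal T$.*

*Proof.* Let $\psi$ be a state of $\mathcal T$ that vanishes on $J$. Write $Z_{2m}^1=(z_k)$. Its entries lie in $W^2_{2m}$, and by Lemma 2.3(ii) the row $(s(z_k))$ is a contraction. Thus $\sum_kz_kP_2^\perp z_k^*\le1$. The state
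$$\psi_m(T)=\frac{\psi\big(\sum_kz_kTz_k^*\big)}{\psi\big(\sum_kz_kz_k^*\big)}$$
vanishes on $J$, and by (5) it satisfies $\psi_m(P_2^\perp)\le(c_1c_2)^{-m}$. A weak\* cluster point of $(\psi_m)$ therefore vanishes on $J$ and on $P_1$. Its GNS representation $\pi$ and cyclic vector $h$ satisfy $\pi(J)\pi(\mathfrak A)h=0$ and $\pi(P_1)h=0$. Apply Lemma 3.1(ii). ∎

Now fix a maximal ideal $J$ of $\mathfrak A$, possibly zero. Choose a maximal ideal $\mathcal J$ of $\mathcal T$ containing $J$. Then $\mathcal J\cap\mathfrak A=J$. Let $\rho:\mathcal T\to\mathcal T/\mathcal J$ be the quotient map, and let
$$I_i=\{d\in D : dP_i^\perp\in\mathcal J\}.$$

**Lemma 3.3.** *The pair $(I_1,I_2)$ is invariant, and $E_i(J\cap A_i)\subseteq I_i$.*

*Proof.* Suppose $I_i=D$. Then $P_{i'}\in\mathcal J$, so $s(a)\in\mathcal J$ for all $a\in A_{i'}^\circ$. By Lemma 2.3(ii), $E(u^{(i')}u^{(i')*})P_{i'}^\perp\in\mathcal J$. Hence $P_{i'}^\perp\in\mathcal J$ as well, which is absurd. So $I_i$ is proper.

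If $d\in I_{i'}$ and $a\in A_i^\circ$, then $ds(a)=dP_{i'}^\perp s(a)\in\mathcal J$. Thus $E(a^*da)P_i^\perp=s(a)^*ds(a)\in\mathcal J$. The last assertion follows from (4). ∎

**Proposition 3.4.** *If $J\cap A_1=J\cap A_2=0$, then $\mathcal J$ is invariant under $\gamma$.*

*Proof.* Suppose not. The stabilizer of $\mathcal J$ is a proper closed subgroup of $\mathbf T$, so it is the group of $k$-th roots of unity for some $k\ge1$. We first show that the unit of $\mathcal T/\mathcal J$ has a lift of degree $k$.

Put $\mathcal J_t=\gamma_t^{-1}(\mathcal J)$. For closed $C\subseteq\mathbf T$, the map $T\mapsto(\rho(\gamma_tT))_{t\in C}$ embeds $\mathcal T/\bigcap_{t\in C}\mathcal J_t$ in $C(C,\mathcal T/\mathcal J)$. Pure states extend to the larger algebra, whose irreducible representations factor through points of $C$. So a primitive ideal containing $\bigcap_{t\in C}\mathcal J_t$ contains some $\mathcal J_t$ with $t\in C$, and equals it by maximality.

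It follows that the $\mathcal J_t$ make up the primitive ideal space of $\mathcal T/\bigcap_{t\in\mathbf T}\mathcal J_t$, and that $\mathcal J_t\mapsto t^k$ is a well defined continuous function on this space. By the Dauns–Hofmann theorem there is $R\in\mathcal T$ with $\rho(\gamma_tR)=t^k1$ for all $t$. Replacing $R$ by its component of degree $k$, we get $R$ of degree $k$ with $\rho(R)=1$. By taking powers of $R$ we can make the degree as large as we wish.

Next we claim:
$$\text{if $b\in\mathcal T_0$ has degree $0$ and $b=P_jbP_j$, then $\rho(b)\in\rho(DP_j)$.} \tag{6}$$
Let $i=j'$ and $\epsilon>0$. Choose $T\in\mathcal T_0$ with $\|\rho(T)-1\|<\epsilon$, homogeneous of a degree $n$ that exceeds the number $L$ given for $b$ by Lemma 2.3(iii). Take $m$ large. Normalizing the adjoints of the entries of $Z_m^i$ gives $w_l\in W_m^i$ with $\sum_l\langle w_l,w_l\rangle=1$, so that $\sum_ls(w_l)^*s(w_l)=P_i^\perp$. We have $Ts(w_l)=s(T[w_l])$ with $T[w_l]\in W^i_{m+n}$. By Lemma 2.3(i) and (ii),
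$$\sum_ls(w_l)^*Ts(w_l)=s(v)\quad\text{for some }v\in W_n^i,$$
and $\|\rho(s(v)-P_i^\perp)\|<\epsilon$. Since $b=P_i^\perp bP_i^\perp$, the element $\rho(b)$ is within $(2\epsilon+\epsilon^2)\|b\|$ of
$$\rho\big(s(v)^*b\,s(v)\big)=\rho\big(\langle v,b[v]\rangle P_i^\perp\big).$$
Hence $\rho(b)$ belongs to the C\*-algebra $\rho(DP_i^\perp)$. Multiplying by $\rho(P_j)$ proves (6).

We finish by showing that $c_j\le1$ for $j=1,2$, which contradicts $c_1c_2>1$. Write $u^{(j)}=(u_l)$.

**Case I(3.4).** *$I_j=0$.*

Let $a\in A_j^\circ$. By (6) there is $d\in D$ with $\rho(s(a)s(a)^*)=\rho(dP_j)$. For $u\in A_j^\circ$, multiplying on the right by $\rho(s(u))$ gives $s(a\langle a,u\rangle-du)\in\mathcal J$. By Lemma 2.3(ii) and $I_j=0$,
$$du=a\langle a,u\rangle\qquad(u\in A_j^\circ).$$
This is an identity in $A_j$, since $E_j$ is faithful. By (B), $\|d\|=\|a\|_2^2$. Therefore
$$c_j\,dd^*\le\sum_lE(du_lu_l^*d^*)=E\Big(a\sum_l\langle a,u_l\rangle\langle u_l,a\rangle\,a^*\Big)\le\|a\|_2^2\,E(aa^*).$$
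Taking norms gives $c_j\|a\|_2^2\le\|a^*\|_2^2$. The same inequality holds with $a^*$ in place of $a$, and $A_j^\circ\neq0$. So $c_j\le1$.

**Case II(3.4).** *$I_j\ne0$.*

For $e\in I_j$ we have $\rho(e)=\rho(eP_j)$. Let $u\in A_j^\circ$, and use (6) to write $\rho(P_juP_j)=\rho(dP_j)$. For $e,f\in I_j$ we get $\rho(euf)=\rho(edf)$. Hence $euf=edf$, because $J\cap A_j=0$. Applying $E$ gives $edf=0$ for all $f\in I_j$, so $ed=0$. Consequently $\rho(eu)=\rho(e\,s(u))$. The row $(s(u_l))$ is a contraction, so
$$c_j\,\rho(ee^*)\le\sum_l\rho(eu_lu_l^*e^*)=\sum_l\rho\big(e\,s(u_l)s(u_l)^*e^*\big)\le\rho(ee^*).$$
As $\rho$ is faithful on $D$, this gives $c_j\le1$. ∎

Gauge invariance forces the elements of $J$ to be small on long words, modulo the ideals $I_i$.

**Lemma 3.5.** *Suppose $\mathcal J$ is invariant under $\gamma$. Let $x\in J$ and $x_0\in\mathfrak A_0$ satisfy $\|x-x_0\|\le\epsilon$. Then there is $L\ge1$ such that*
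$$\big\|\langle x_0w,x_0w\rangle+I_i\big\|_{D/I_i}\le\epsilon^2\|w\|_2^2\qquad(w\in W^i_{>L},\ i=1,2).$$

*Proof.* Take $L$ from Lemma 2.3(iii) for $x_0$. Since $\|\rho(x_0)\|\le\epsilon$,
$$\rho\big(s(x_0w)^*s(x_0w)\big)\le\epsilon^2\rho\big(s(w)^*s(w)\big).$$
Average this inequality over the action of $\mathbf T$ on $\mathcal T/\mathcal J$. By Lemma 2.3(i) and (ii), the result is $\rho(\langle x_0w,x_0w\rangle P_i^\perp)\le\epsilon^2\rho(\langle w,w\rangle P_i^\perp)$. Finally, $d\mapsto\rho(dP_i^\perp)$ is a \*-homomorphism with kernel $I_i$. ∎

## §4. Maximal ideals.

The faithfulness of $E$ keeps $\mathfrak A$ away from the compact operators $\mathcal K(F)$ of the Hilbert module $F$.

**Lemma 4.1.** *$\mathfrak A\cap\mathcal K(F)=0$.*

*Proof.* Otherwise, functional calculus gives positive contractions $x,y\in\mathfrak A\cap\mathcal K(F)$ with $yx=y\ne0$. Since $x$ is positive and compact, there is a row $u=(u_1,\dots,u_p)$ in $\mathfrak A$ whose operator $U:D^p\to F$ satisfies $\|UU^*-x\|\le\frac12$. Then $G=UU^*+1-x$ is invertible, $\|G^{-1}\|\le2$, and $yG=yUU^*$.

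Let $z=(z_1,\dots,z_n)$ be an $E$-contractive row, with operator $Z:D^n\to F$. Then $yZ=yUM$, where
$$M=U^*G^{-1}Z\in M_{p,n}(D),\qquad\|M\|\le2\|U\|.$$
By Lemma 2.2, $yz=yuM$ holds as an identity between rows over $\mathfrak A$. Thus $\|yzz^*y\|\le4\|U\|^2\|uu^*\|$, a bound that does not depend on $z$. This contradicts (5). ∎

We keep the notation $J$, $\mathcal J$, $\rho$ and $I_i$ of §3.

**Proposition 4.2.** *If $J\cap A_1=J\cap A_2=0$, then $J=0$.*

*Proof.* Let $x\in J$ and $\epsilon>0$, and choose $x_0\in\mathfrak A_0$ with $\|x-x_0\|\le\epsilon$. By Proposition 3.4, Lemma 3.5 applies and gives a number $L$.

**Case I(4.2).** *$I_1=I_2=0$.*

We show that $x$ is compact. Let $Q_i$ be the projection of $F$ onto the closure of $W^i$. It commutes with $D$ and with $A_{i'}$. For $a\in A_i^\circ$, as in the construction of Julg and Valette [14],
$$(Q_ia-aQ_i)[\xi]=a\langle1,\xi\rangle-\langle a^*,\xi\rangle .$$
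By the Leibniz rule there are finitely many $y_k,z_k\in\mathfrak A_0$ such that
$$x_0\xi=Q_i[x_0\xi]+\sum_ky_k\langle z_k,\xi\rangle\qquad(\xi\in W^i).$$
Put $\eta=Q_i[x_0\xi]\in W^i$ and $r(\xi)=\sum_k\|y_k\|\,\|\langle z_k,\xi\rangle\|$.

Let $v$ be a sum of reduced words of length $L$ beginning with type $i'$, with $\|v\|_2\le1$. Then $\xi v$ lies in $W^1_{>L}$ or in $W^2_{>L}$, and $\|\xi v\|_2\le\|\xi\|_2$ by (2). Lemma 3.5 gives $\|x_0\xi v\|_2\le\epsilon\|\xi\|_2$, and so
$$\|\eta v\|_2\le\epsilon\|\xi\|_2+r(\xi).$$
By (2) and (B), the supremum of the left side over all such $v$ is $\|\eta\|_2$. Therefore
$$\|x_0[\xi]\|_2\le\epsilon\|\xi\|_2+2r(\xi),$$
first for $\xi\in W^i$ and then, by continuity, for all $\xi\in Q_iF$.

Let $(e_\lambda)$ be an approximate unit of $\mathcal K(Q_iF)$. Then $r((1-e_\lambda)[\xi])\to0$ uniformly on the unit ball of $Q_iF$. So $x_0Q_i$ is at distance at most $\epsilon$ from $\mathcal K(F)$. The projection $1-Q_1-Q_2$ is compact, so $x$ is at distance at most $3\epsilon$ from $\mathcal K(F)$. As $\epsilon$ is arbitrary, Lemma 4.1 gives $x=0$.

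**Case II(4.2).** *One of $I_1$ and $I_2$ is nonzero.*

If $0\ne d\in I_{i'}$, then by (B) there is $a\in A_i^\circ$ with $E(a^*d^*da)\ne0$, and this element lies in $I_i$. So both ideals are nonzero. If $d\in I_1\cap I_2$, then $\rho(d)=\rho(dP_1P_2)=0$. So $I_1\cap I_2=0$.

We claim that
$$y\in A_i\text{ and }yA_iI_{i'}=0\quad\text{imply}\quad y=0. \tag{7}$$
Say $i=1$, and fix a nonzero $d\in I_1$. Let $w$ be a reduced word that begins and ends with type $2$, and put $\xi=d^*w^*\in W^2$. By (3), $\langle\xi,\xi\rangle\in I_2$. For $b\in yA_1$, formula (2) gives
$$\langle\xi b^*,\xi b^*\rangle=E\big(b\langle\xi,\xi\rangle b^*\big)=0,$$
so $bwd=0$. Every reduced word in $W^2$ has the form $w$ or $aw$, with $w$ as above and $a\in A_1^\circ$. Hence $yW^2d=0$.

Take a representation $\pi$ of $\mathfrak A$ with kernel $J$, and a nonzero vector $h$ in the range of $\pi(d)$. By Lemma 3.1(i), $J\cup\{y\}$ generates a proper ideal. Since $J$ is maximal, $y\in J\cap A_1=0$. This proves (7).

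Let $X_i$ be the linear span of $A_iI_{i'}$. By (7) and the faithfulness of $E_i$, the algebra $A_i$ acts faithfully on the closure of $X_i$ in $F$. Hence, for every $y\in\mathfrak A$,
$$\|y\|_2\le\|\Phi_i(y^*y)\|^{1/2}=\sup\{\|yz\|_2 : z\in X_i,\ \|z\|_2\le1\}. \tag{8}$$

We use (8) repeatedly, alternating between $i=1$ and $i=2$. Suppose $w$ lies in the span of $(D+W^i)I_{i'}$ and $z\in X_{i'}$. Then $E(z)\in I_i$, so $wE(z)=0$ and $wz=w(z-E(z))$. Thus $wz$ lies in the span of $W^{i'}I_i$, and its words are one letter longer than those of $w$. Also $\|wz\|_2\le\|w\|_2\|z\|_2$ by (2).

Starting with $y=x$ and applying (8) a total of $L+2$ times, we obtain an index $i$ and an element $w$ in the span of $W^i_{>L}I_{i'}$ such that
$$\|w\|_2\le1,\qquad\|xw\|_2\ge\|x\|_2-\epsilon .$$
The element $\langle x_0w,x_0w\rangle$ lies in $I_{i'}$, on which the quotient map $D\to D/I_i$ is isometric. So Lemma 3.5 gives $\|x_0w\|_2\le\epsilon$, and therefore $\|x\|_2\le3\epsilon$. As $\epsilon$ is arbitrary, Lemma 2.2 gives $x=0$. ∎

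*Proof of Theorem 1.* The assertion about maximal ideals is Proposition 4.2. Clearly (a) implies (b).

Assume (b). Let $(I_1,I_2)$ be an invariant pair, and let $K$ be an ideal of $A_i$ with $E_i(K)\subseteq I_i$. Let $a\in K$ and let $w\in W^i$ be a reduced word. Absorbing the first letter of $w$ into $a$ if it has type $i$, we write $aw=bv$. Here $b\in K$, and either $v=1$ or $v$ is a reduced word that begins with type $i'$ and ends with type $i$. By (2) and (3),
$$\langle aw,aw\rangle=E\big(v^*E(b^*b)v\big)\in I_i .$$
Take a state $\chi$ of $D$ that vanishes on $I_i$. The GNS representation $\pi$ of $\chi\circ E$ and its cyclic vector $h$ satisfy $\pi(K)\pi(W^i)h=0$. By Lemma 3.1(i), no element of $K$ is full. So $K=0$, and (c) holds.

Assume (c), and let $J$ be a maximal ideal of $\mathfrak A$. Lemma 3.3 and (c) give $J\cap A_1=J\cap A_2=0$. By Proposition 4.2, $J=0$. Hence $\mathfrak A$ is simple. ∎

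## §5. Simple factors and simple amalgams.

*Proof of Theorem 2.* By Lemma 2.1, $\kappa_i=\operatorname{Ind}(E_i)\ge2$. These numbers are not both $2$, so (1) holds. Condition (b) of Theorem 1 holds because each $A_i$ is simple. ∎

*Proof of Theorem 3.* The only invariant pair is $(0,0)$, and each $E_i$ is faithful. So condition (c) holds, and (1) implies simplicity.

Suppose now that (1) fails. First note that $\kappa_i>1$. Otherwise, applying Lemma 2.1(i) to rows $(1,a)$ gives a representation $\pi$ of $A_i$ that vanishes on $A_i^\circ$. Then $\pi(E_i(a^*a))=\pi(a^*a)=0$ for $a\in A_i^\circ$. As $D$ is simple, this forces $A_i=D$. Thus both $\kappa_i$ are finite and $(\kappa_1-1)(\kappa_2-1)\le1$.

Let $\pi_i$ be the representation of $A_i$ given by Lemma 2.1(i). The simple algebra $D$ embeds in both $\pi_1(A_1)$ and $\pi_2(A_2)$. Two C\*-algebras with a common unital subalgebra embed in their full amalgamated free product [2]. So there is a nonzero \*-representation $\pi$ of the algebraic amalgamated free product of $A_1$ and $A_2$ whose restriction to $A_i$ factors through $\pi_i$.

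If $u$ is an $E_i$-contractive row in $A_i^\circ$, then so is the row $(1,u)$ in $A_i$, and hence $\|\pi(uu^*)\|\le\kappa_i-1$. Normalizing, we get for every row $a$ in $A_i^\circ$ the matrix inequality
$$\pi(a^*a)\le(\kappa_i-1)\,\pi\big(E_i(a^*a)\big).$$
Let $w$ be a sum of reduced words of length $n$ with letters of types $i_1,\dots,i_n$. Applying the inequality to one letter at a time gives
$$\|\pi(w)\|^2\le\prod_{l=1}^n(\kappa_{i_l}-1)\cdot\|w\|_2^2\le C^2\|w\|_2^2,\qquad C^2=\max(1,\kappa_1-1,\kappa_2-1).$$

An element $z$ of length at most $n$ is a sum of an element of $D$ and $2n$ such terms, and these are mutually orthogonal in $F$. So $\|\pi(z)\|\le C(2n+1)\|z\|_{\mathfrak A}$. As in the spectral radius argument of [8], apply this to $(z^*z)^p$, take roots and let $p\to\infty$. We obtain $\|\pi(z)\|\le\|z\|_{\mathfrak A}$. Thus $\pi$ defines a representation of $\mathfrak A$.

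If $\mathfrak A$ were simple, then each $\pi_i$ would be faithful. Lemma 2.1 would give $\kappa_i=\operatorname{Ind}(E_i)\ge2$, and since (1) fails, both indices would equal $2$. This is the excluded case. ∎

*Proof of Corollary 4.* Embed $D=B\oplus B$ diagonally in $A_2=M_2(B)$, and in $A_1=M_2(A)$ by $b\oplus c\mapsto\operatorname{diag}(b,\theta(c))$. Use the expectations induced by the given ones. By Ueda's theorem [22], the reduced HNN extension is the corner of $\mathfrak A$ cut down by $1\oplus0$.

The row $(1,e_{12}+e_{21})$ shows that $\kappa_2\ge2$. Suppose $B\ne A$; the case $\theta(B)\ne A$ is symmetric. Take $a\in A$ with expectation $0$ onto $B$ and $\|a\|_2=1$. The row $(e_{11},ae_{11},e_{12})$ shows that $\kappa_1=\operatorname{Ind}(E_1)\ge3$. So (1) holds. Every nonzero ideal of $A_2$ meets $D$, which lies in the simple algebra $A_1$. So (b) holds. Hence $\mathfrak A$ is simple, and so is its corner. ∎

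**Remark 5.1.** For $D=\mathbf C$ the lower index is easily computed.

If $A=C(X)$ with a measure $\mu$ of full support, then $1/\kappa=\max_x\mu(\{x\})$. Indeed, Bessel's inequality gives $\sum_k|u_k(x)|^2\le1/\mu(\{x\})$ for every contractive row. Conversely, if $\kappa<\infty$, then Lemma 2.1(i) gives a point $x$ with $|f(x)|^2\le\kappa\int|f|^2\,d\mu$ for all $f$, so $\mu(\{x\})\ge1/\kappa$.

If $A$ is finite dimensional, then the normalized matrix units form an orthonormal basis. It follows that $\kappa$ is the minimum of $\sum_l1/\alpha_l$ over the matrix summands, where the $\alpha_l$ are the eigenvalues of the density of the state on the summand. This sum is at least $4$ on each noncommutative summand.

Thus for $D=\mathbf C$, condition (1) specializes to the conditions in the two conjectures of [7, §7].

**Example 5.2.** In Theorem 2 it is not enough that one factor be simple, and in Theorem 1(b) it is not enough to consider elements of $D$.

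Let $D=\mathbf Cp\oplus\mathbf Cq$. Let $A_2=M_2(\mathbf C)$, with $p=e_{11}$, $q=e_{22}$ and the diagonal expectation. Let $A_1=M_2(\mathbf C)\oplus\mathbf C$, with $q=e_{11}\oplus0$, $p=e_{22}\oplus1$ and
$$E_1(a\oplus\lambda)=a_{11}q+\tfrac13(2a_{22}+\lambda)p .$$
Normalized matrix units give $\kappa_1\ge5/2$ and $\kappa_2=2$, so (1) holds. The algebra $A_2$ is simple, so every nonzero element of $D$ is full. But $(\mathbf Cp,\mathbf Cq)$ is an invariant pair, and $E_1$ maps the ideal $0\oplus\mathbf C$ into $\mathbf Cp$. By Theorem 1, $\mathfrak A$ is not simple.

## §6. Conjectures.

The results above do not decide simplicity when (1) fails and neither Theorem 2 nor Theorem 3 applies. Even under (1), they say nothing about traces, and they do not describe the ideals that are not maximal. We expect the following two statements to be true, but have not proved them.

**Conjecture 6.1.** If $D$ is simple and (1) holds, then every tracial state $\tau$ of $\mathfrak A$ satisfies $\tau=\tau\circ E$.

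**Conjecture 6.2.** If $D$ is finite dimensional and (1) holds, then every nonzero ideal of $\mathfrak A$ contains a nonzero element of $A_1$ or of $A_2$.

## References.

[1] D. Avitzour, *Free products of C\*-algebras*, Trans. Amer. Math. Soc. **271** (1982).

[2] B. Blackadar, *Weak expectations and nuclear C\*-algebras*, Indiana Univ. Math. J. **27** (1978).

[3] E. Blanchard, K. Dykema, *Embeddings of reduced free products of operator algebras*, Pacific J. Math. **199** (2001).

[4] E. Breuillard, M. Kalantar, M. Kennedy, N. Ozawa, *C\*-simplicity and the unique trace property for discrete groups*, Publ. Math. IHÉS **126** (2017).

[5] R. S. Bryder, N. Ivanov, T. Omland, *C\*-simplicity of HNN extensions and groups acting on trees*, Ann. Inst. Fourier **70** (2020).

[6] K. Dykema, *Faithfulness of free product states*, J. Funct. Anal. **154** (1998).

[7] K. Dykema, *Simplicity and the stable rank of some free product C\*-algebras*, Trans. Amer. Math. Soc. **351** (1999).

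[8] K. Dykema, U. Haagerup, M. Rørdam, *The stable rank of some free product C\*-algebras*, Duke Math. J. **90** (1997).

[9] F. Flores, M. Klisse, M. Ó Cobhthaigh, M. Pagliero, *Selfless reduced free products and graph products of C\*-algebras*, arXiv:2510.24675.

[10] D. Gao, S. Kunnawalkam Elayavalli, G. Patchell, L. Teryoshin, *Selfless reduced amalgamated free products and HNN extensions*, arXiv:2604.06982.

[11] K. Hasegawa, *Bass–Serre trees of amalgamated free product C\*-algebras*, Int. Math. Res. Not. (2019).

[12] N. Ivanov, *On the structure of some reduced amalgamated free product C\*-algebras*, Internat. J. Math. **22** (2011).

[13] N. Ivanov, T. Omland, *C\*-simplicity of free products with amalgamation and radical classes of groups*, J. Funct. Anal. **272** (2017).

[14] P. Julg, A. Valette, *K-theoretic amenability for $SL_2(\mathbf Q_p)$, and the action on the associated tree*, J. Funct. Anal. **58** (1984).

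[15] M. Kalantar, M. Kennedy, *Boundaries of reduced C\*-algebras of discrete groups*, J. Reine Angew. Math. **727** (2017).

[16] K. McClanahan, *Simplicity of reduced amalgamated products of C\*-algebras*, Canad. J. Math. **46** (1994).

[17] D. Olesen, G. K. Pedersen, *Applications of the Connes spectrum to C\*-dynamical systems*, J. Funct. Anal. **30** (1978).

[18] W. Paschke, N. Salinas, *C\*-algebras associated with free products of groups*, Pacific J. Math. **82** (1979).

[19] M. Pimsner, S. Popa, *Entropy and index for subfactors*, Ann. Sci. École Norm. Sup. **19** (1986).

[20] R. T. Powers, *Simplicity of the C\*-algebra associated with the free group on two generators*, Duke Math. J. **42** (1975).

[21] J. Schweizer, *Dilations of C\*-correspondences and the simplicity of Cuntz–Pimsner algebras*, J. Funct. Anal. **180** (2001).

[22] Y. Ueda, *Remarks on HNN extensions in operator algebras*, Illinois J. Math. **52** (2008).

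[23] D. Voiculescu, *Symmetries of some reduced free product C\*-algebras*, Lecture Notes in Math. **1132**, Springer, 1985.
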